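\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\LL}{\mathcal L}
\newcommand{\DD}{\mathcal D}
\newcommand{\fa}{\mathfrak a}
\newcommand{\bx}{\mathbf x}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\trig}{trig}

\begin{document}

\title{An example of rapid mixing without entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

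\begin{abstract}
We construct a $C^\infty$ volume preserving diffeomorphism of a compact manifold which has zero topological entropy, although the correlations of all smooth functions decay faster than every power of the time. It also satisfies the classical central limit theorem. Hence the theorem of Dolgopyat, Kanigowski and Rodriguez Hertz that exponential mixing implies the Bernoulli property has no analogue for rapid mixing, even if only positive topological entropy is asked for.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $\T=\R/\Z$ and smooth means $C^\infty$. A \emph{smooth system} $(M,\mu,T)$ consists of a compact connected manifold $M$ without boundary, a probability measure $\mu$ given by a smooth volume form, and a smooth diffeomorphism $T$ preserving $\mu$. For real functions $A,B$ on $M$ we write
$$\Cor_n(A,B)=\int A\cdot B\circ T^n\,d\mu-\int A\,d\mu\int B\,d\mu .$$
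The system is \emph{exponentially mixing} if $|\Cor_n(A,B)|\le Ce^{-cn}\|A\|_{C^r}\|B\|_{C^r}$ for some $r,C,c>0$. It is \emph{rapidly mixing} if for every $p$ there are $r$ and $C$ such that
$$|\Cor_n(A,B)|\le Cn^{-p}\|A\|_{C^r}\|B\|_{C^r}\qquad(n\ge1).$$

Dolgopyat proved rapid mixing for large classes of hyperbolic flows \cite{Do98} and of compact group extensions of hyperbolic maps \cite{Do02}. These systems have positive entropy. For smooth systems of zero entropy the known rates are polynomial, as for horocycle flows \cite{Ra}, their time changes \cite{FU} and some flows on the torus \cite{Fa01}. At the other end of the scale, Dolgopyat, Kanigowski and Rodriguez Hertz \cite{DKRH} showed that speed of mixing alone can force positive entropy.

\medskip
\noindent{\bf Theorem D-K-RH.} {\em An exponentially mixing smooth system is isomorphic to a Bernoulli shift. In particular its entropy is positive.}
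\medskip

Dolgopyat, Dong, Kanigowski and N\'andori \cite{DDKN} posed the general problem of deciding which statistical properties of a smooth system imply which ergodic ones. For each $p$ they constructed a system that mixes at rate $n^{-p}$ and is not Bernoulli. Their manifold depends on $p$, and the system has positive entropy. This leaves the range between polynomial and exponential rates:
\begin{center}
\emph{Must a rapidly mixing smooth system have positive entropy?}
\end{center}
To our knowledge this has been open. We know of no earlier rapidly mixing smooth system that even fails to be Bernoulli.

The parallel question for the central limit theorem has been settled. Zero entropy examples were found among $C^r$ diffeomorphisms with $r$ finite \cite{DDKN}, then among analytic flows \cite{DFK}, and very recently among analytic diffeomorphisms of zero topological entropy \cite{GB}. We answer the question on mixing in the negative, by an example that satisfies the central limit theorem as well.

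\medskip
\noindent{\bf Main Theorem.} {\em There is a smooth system $(M,\mu,T)$, with $T$ the time-one map of a smooth flow preserving $\mu$, which has the following properties.
\begin{enumerate}
\item $\frac1n\log\sup_M\|DT^n\|\to0$. In particular $h_{\rm top}(T)=0$.
\item For every $p\in\N$ there are $r\in\N$ and $C>0$ such that for all smooth $A,B$ and all $n\ge1$,
$$|\Cor_n(A,B)|\le Cn^{-p}\|A\|_{C^1}\|B\|_{C^r}.$$
\item For every smooth real $B$ with $\int B\,d\mu=0$, the sums $N^{-1/2}\sum_{n=0}^{N-1}B\circ T^n$ converge in law to the centered normal law of variance $\sigma^2(B)=\sum_{n\in\Z}\Cor_n(B,B)$. Moreover $\sigma^2(B)>0$ for some such $B$.
\end{enumerate}}
\medskip

\begin{rem} Some comments on the statement are in order.
\begin{enumerate}
\item The proof gives (2) for the flow at all real times $t\ge1$. Our manifold has dimension $577$, which we have not tried to lower.
\item The new points are (2) and its coexistence with (3). Properties (1) and (3) alone do not improve on the existence result of \cite{GB}, where the example is analytic.
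\item As in \cite{Do98,Do02}, the number $r$ grows with $p$. We claim no superpolynomial rate in a fixed finite smoothness class.
\end{enumerate}
\end{rem}

\begin{ques}
Can a smooth system of zero entropy mix faster than every power for all $C^1$ functions? Can a real-analytic system of zero entropy be rapidly mixing?
\end{ques}

Our starting point is the idea behind the counterexample of Huang, Shao and Ye \cite{HSY} on polynomial multiple averages. They take a skew product over an irrational rotation, in which a cocycle of Kosloff and Voln\'y \cite{KV} walks through a random scenery. The walk is sublinear, so the entropy vanishes. Yet at sufficiently sparse times it occupies distinct sites, so the values read there are independent. As in \cite{DDKN}, we replace the scenery by a homogeneous space. Two obstacles then have to be removed.

First, a smooth real cocycle of zero mean over a Diophantine rotation is bounded. We therefore use cocycles with values in $\SL_2(\R)$. There a slow oscillation, once present, amplifies exponentially small perturbations, and these can be made to produce the next oscillation. We obtain four cocycles of subexponential growth such that on each time interval of length $s$ one of them is hyperbolic with exponent $s^{-o(1)}$. The construction is an approximation by conjugation \cite{AK}. The alternation of scales comes from Yoccoz \cite{Yo} and Fayad \cite{Fa02}, and amplification of small perturbations was used by Bochi \cite{Bo} and by Wang and You \cite{WY} to lower Lyapunov exponents.

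Second, the rotation is a factor, so the skew product does not mix. We destroy this factor by passing to a special flow whose roof is read from the scenery. Following \cite{Do98}, we split correlations according to the frequency in the flow direction. For frequencies away from zero we use the temporal distance function of \cite{Ch,Do98}, with two commuting unipotent groups in place of a Markov partition. For frequencies near zero we iterate a decomposition in the manner of Gordin \cite{Go}.

\section{Proof of the main result}

We first collect facts about the scenery. Then we construct the cocycles and the flow, and finally we prove the estimates. The letters $C,c$ denote positive constants that may change from line to line, and $C_r$ may depend on $r$. Matrices carry the operator norm.

\subsection{Decay of matrix coefficients}

Let $G=\SL_{24}(\R)$, let $\Gamma$ be a cocompact lattice in $G$ (see \cite{Borel}), and let $\nu$ be the invariant probability measure on $Y=G/\Gamma$. A right-invariant Riemannian metric on $G$ induces a distance $d$ on $Y$. We have $d(e^Zy,y)\le C\|Z\|$, and the map $y\mapsto gy$ has Lipschitz constant at most $C\|g\|\|g^{-1}\|$.

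Along the diagonal of $G$ lie twelve commuting copies of $\SL_2(\R)$. We call them \emph{blocks} and label them $G_{i,k}$, where $1\le i\le4$ and $1\le k\le3$. For a block $G_*$ and a Lipschitz function $\psi$ on $Y$ put $S_*(\psi)=\|\psi\|_2+\|\partial_*\psi\|_2$, where $\partial_*$ generates the subgroup $\SO(2)$ of $G_*$.

\begin{thm}[{\cite[Chapter V, Section 3]{HT}}]\label{thm-decay}
For every block $G_*$, every $h\in G_*$ and all Lipschitz functions $\psi_1,\psi_2$ of zero mean,
$$\Big|\int\psi_1\cdot\psi_2\circ h\,d\nu\Big|\le C\|h\|^{-1/2}S_*(\psi_1)S_*(\psi_2).$$
\end{thm}

In its usual form this result concerns a unitary representation of $\SL_2(\R)\ltimes\R^2$ without nonzero $\R^2$-invariant vectors. It bounds the matrix coefficients of unit $\SO(2)$-eigenvectors by the Harish-Chandra function $\Xi(h)\le C\|h\|^{-1/2}$. Every block lies in such a semidirect product inside $G$, and $\R^2$ acts ergodically on $Y$ by Moore's theorem \cite{Mo}. Summing over eigenvectors with the Cauchy--Schwarz inequality gives the form above.

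Let $Z\neq0$ be a nilpotent element of the Lie algebra of a block. Since $\|e^{vZ}\|\ge|v|\|Z\|$, expanding the square shows that for every Lipschitz $\psi$,
\begin{equation}\label{eq-avg}
\Big\|\int_0^1\psi\circ e^{vZ}\,dv-\int\psi\,d\nu\Big\|_2\le C\|Z\|^{-1/4}\|\psi\|_{\rm Lip}.
\end{equation}

{\bf From now on $\varphi$ is a fixed nonzero smooth real function on $Y$ with $\int\varphi\,d\nu=0$ and $|\varphi|\le1/4$.} Let $Z^+$ and $Z^-$ be nonzero nilpotent elements of the Lie algebras of $G_{i,1}$ and $G_{i,2}$, for some $i$. We call
$$\theta=\varphi-\varphi\circ e^{Z^+}-\varphi\circ e^{Z^-}+\varphi\circ e^{Z^++Z^-}$$
a \emph{second difference of size} $m=\min(1,\|Z^+\|)\min(1,\|Z^-\|)$.

\begin{lem}\label{lem-second}
A second difference of size $m$ satisfies $\|\theta\|_2\ge cm$, $\|\theta\|_\infty\le Cm$ and $S_{i',3}(\theta)\le Cm$ for all $i'$. The constants depend only on $Y$ and $\varphi$.
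\end{lem}

\begin{proof}
The upper bounds follow from the mean value theorem, because different blocks commute.

For the lower bound, let $\psi$ have zero mean and satisfy $S_*(\psi)\le\Lambda\|\psi\|_2$, and let $Z\ne0$ be nilpotent in the Lie algebra of $G_*$. By Theorem \ref{thm-decay} there is $\Lambda'>0$, depending only on $\Lambda$, such that $\|\psi-\psi\circ e^{nZ}\|_2\ge\|\psi\|_2$ whenever $n\|Z\|\ge\Lambda'$. Take the least such $n\in\N$. The triangle inequality gives
$$\|\psi-\psi\circ e^Z\|_2\ge n^{-1}\|\psi\|_2\ge(1+\Lambda')^{-1}\min(1,\|Z\|)\|\psi\|_2 .$$
Applied to $\varphi$ and $Z^-$, this shows that $\psi=\varphi-\varphi\circ e^{Z^-}$ has norm at least $c\min(1,\|Z^-\|)$. As $S_{i,1}(\psi)\le C\min(1,\|Z^-\|)$, we may apply it again to $\psi$ and $Z^+$.
\end{proof}

\subsection{Construction of the cocycles}

Let $\omega=(\sqrt5-1)/2$ and $\alpha=(\omega,1)$, and let $\partial$ be differentiation along $\alpha$ on $\T^2$. A smooth map $\fa:\T^2\to\mathfrak{sl}_2(\R)$ generates a \emph{smooth cocycle} $h_u:\T^2\to\SL_2(\R)$, $u\in\R$, by
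$$h_0=I,\qquad \tfrac{d}{du}h_u(z)=\fa(z+u\alpha)h_u(z).$$
For smooth $H:\T^2\to\SL_2(\R)$ put $\DD H=(\partial H)H^{-1}$. This map generates the cocycle $H(z+u\alpha)H(z)^{-1}$, and
\begin{equation}\label{eq-prod}
\DD(H\Omega)=\DD H+\Ad(H)\DD\Omega .
\end{equation}
We write
$$a(\tau)=\begin{pmatrix}e^{\tau/2}&0\\0&e^{-\tau/2}\end{pmatrix},\quad e_+=\begin{pmatrix}0&1\\0&0\end{pmatrix},\quad e_-=\begin{pmatrix}0&0\\1&0\end{pmatrix},\quad n_\pm(v)=I+ve_\pm ,$$
so that $\Ad(a(\tau))e_\pm=e^{\pm\tau}e_\pm$. A map into $\SL_2(\R)$ and its pointwise inverse have the same $C^r$ norm.

\begin{prop}\label{prop-cocycle}
There are smooth cocycles $h^1,\dots,h^4$ with the following properties.
\begin{enumerate}
\item[(a)] For each $i$, $\sup_z\log\|h^i_u(z)\|=o(|u|)$ as $|u|\to\infty$.
\item[(b)] For each $i$ and each large $s$ one can write $h^i_u=L_u\,a(\tau_u)K^{-1}$ for $|u|\le s$. Here $K,L_u:\T^2\to\SL_2(\R)$ and $\tau_u:\T^2\to\R$ are smooth, $K$ does not depend on $u$, and for all $r$
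$$\|L_u\|_{C^r}+\|\tau_u\|_{C^r}\le\exp(C_r\sqrt s).$$
\item[(c)] Let $\ep>0$ and let $s$ be large in terms of $\ep$. For every $z\in\T^2$ there are $i$ and nonzero nilpotent matrices $Z^\pm$ such that $Z_u^\pm=\Ad(h^i_u(z))Z^\pm$ satisfy
$$\pm\log\frac{\|Z^\pm_{u'}\|}{\|Z^\pm_u\|}\ge s^{-\ep}(u'-u)-s^\ep\qquad(-s\le u\le u'\le s).$$
\end{enumerate}
\end{prop}

\begin{proof}
{\bf Step 1}: The scales.

For every $q\ge1$ there is $k\in\Z^2$ with $|k|\le Cq$ and $1/(2q)\le k\cdot\alpha\le1/q$. Indeed $\omega>1/2$, and $\omega^j=k\cdot\alpha$ for a vector $k$ of signed Fibonacci numbers with $|k|\le C\omega^{-j}$.

Put $R_1=10$ and $R_{n+1}=R_n^{6n}$. Then
\begin{equation}\label{eq-log}
\log R_{n+2}=36n(n+1)\log R_n\le C\sqrt{R_n}.
\end{equation}
Choose $k_n,k_n'\in\Z^2$ such that $q_n=1/(k_n\cdot\alpha)$ and $q_n'=1/(k_n'\cdot\alpha)$ satisfy
$$R_n^3\le q_n\le2R_n^3,\qquad100\sqrt{R_{n+2}}\le q_n'\le200\sqrt{R_{n+2}},$$
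and $|k_n|\le Cq_n$, $|k_n'|\le Cq_n'$. Let $\trig$ be either $\cos$ or $\sin$, the same for all $n$, and set
$$E_n(z)=R_n\sin(4\pi k_n\cdot z),\qquad D_n(z)=\frac{q_n'}{10q_n}\trig(2\pi k_n'\cdot z),\qquad\Delta_n=D_n+E_{n+2}.$$
The term $D_n$ will give the hyperbolicity, and $E_n$ will serve as the amplifier. Let $\psi_1=E_1$, $\psi_2=E_2$ and $\psi_{n+2}=\psi_n+\Delta_n$. The definitions give
\begin{equation}\label{eq-psi}
|\partial E_n|\le\frac{4\pi}{R_n^{2}},\qquad|\partial\Delta_n|\le\frac1{q_n},\qquad|\psi_n-E_n|\le C\sqrt{R_n},\qquad\|\psi_n\|_{C^r}\le R_n^{C_r}.
\end{equation}

\medskip
\noindent{\bf Step 2}: Following $a(\Delta_n)$ by unipotent moves.

For $j=1,\dots,4$ let $\eta_j$ be a smooth function equal to $0$ on the left of $I_j=[\frac{4j-3}{16},\frac{4j-1}{16}]$ and to $1$ on its right. For $\vartheta\in[0,1]$, $|\delta|\le1$ and $\lambda=e^{\delta/2}$ put
$$\Upsilon(\vartheta,\delta)=n_+\big(\eta_4(\vartheta)(\lambda-\lambda^2)\big)\,n_-\big(-\eta_3(\vartheta)/\lambda\big)\,n_+\big(\eta_2(\vartheta)(\lambda-1)\big)\,n_-\big(\eta_1(\vartheta)\big).$$
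Then $\Upsilon=I$ for $\vartheta$ near $0$, and multiplying out gives $\Upsilon=a(\delta)$ for $\vartheta$ near $1$. The matrix $(\partial_\vartheta\Upsilon)\Upsilon^{-1}$ is a multiple of $e_-$ on $I_1\cup I_3$, where $\sin4\pi\vartheta\ge1/2$. It is a multiple of $e_+$ on $I_2\cup I_4$, where $\sin4\pi\vartheta\le-1/2$. Elsewhere it vanishes.

For $z\in\T^2$ let $\vartheta\in[0,1)$ represent $k_n\cdot z$, and put
$$z^-=z-\vartheta q_n\alpha,\qquad\delta=\Delta_n(z^-+q_n\alpha)-\Delta_n(z^-),\qquad\Omega_n(z)=\Upsilon(\vartheta,\delta)\,a(\Delta_n(z^-)).$$
By \eqref{eq-psi} we have $|\delta|\le1$ and $|\Delta_n(z^-)-\Delta_n(z)|\le1$. On both sides of the set $\{k_n\cdot z=0\}$ we have $\Omega_n(z)=a(\Delta_n(z-\vartheta'q_n\alpha))$, where $\vartheta'$ is the representative of $k_n\cdot z$ close to $0$. So $\Omega_n$ is smooth on $\T^2$. Off that set, $z^-$ and $\delta$ are locally constant along $\alpha$, whence $\DD\Omega_n=q_n^{-1}(\partial_\vartheta\Upsilon)\Upsilon^{-1}$. The chain rule gives
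$$\|\Omega_na(-\Delta_n)\|_{C^r}+\|\DD\Omega_n\|_{C^r}\le R_{n+2}^{C_r}.$$
On the support of the $e_\pm$ component of $\DD\Omega_n$ we have $\pm E_n\le-R_n/2$. With \eqref{eq-log} and \eqref{eq-psi} this yields
\begin{equation}\label{eq-small}
\|\Ad(a(\psi_n))\DD\Omega_n\|_{C^r}\le\exp\big(C_r\sqrt{R_n}-R_n/2\big).
\end{equation}

\medskip
\noindent{\bf Step 3}: Passing to the limit.

Let $H_1=a(\psi_1)$, $H_2=a(\psi_2)$ and $H_{n+2}=H_n\Omega_n$. Write $H_n=K_na(\psi_n)$. Then
$$K_{n+2}=K_n\,a(\psi_n)\,\big(\Omega_na(-\Delta_n)\big)\,a(-\psi_n).$$
The product of the last three factors has $C^r$ norm at most $\exp(C_rR_n)$. Since $\sum_{j\le n}R_j\le2R_n$, we get for $n\ge3$
\begin{equation}\label{eq-K}
\|K_n\|_{C^r}\le\exp(C_rR_{n-2})\le\exp(C_r\sqrt{R_n}).
\end{equation}
By \eqref{eq-prod}, \eqref{eq-small} and \eqref{eq-K}, $\|\DD H_{n+2}-\DD H_n\|_{C^r}\le C_re^{-R_n/3}$. Thus along either parity of $n$ the maps $\DD H_n$ converge to a smooth map $\fa$, and $\|\fa-\DD H_n\|_{C^r}\le C_re^{-R_n/3}$. The two parities and the two choices of $\trig$ give our four cocycles.

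Let $h$ be one of them, let $n\ge3$ have its parity, and let $|u|\le R_n^2$. Put
$$\tau_u(z)=\psi_n(z+u\alpha)-\psi_n(z),\qquad\tilde h_u(z)=K_n(z+u\alpha)a(\tau_u(z))K_n(z)^{-1}.$$
Then $\tilde h$ is the cocycle generated by $\DD H_n$. By \eqref{eq-psi}, $|\tau_u|\le C\sqrt{R_n}$, and so $\|\tilde h_u\|_{C^r}\le\exp(C_r\sqrt{R_n})$. The map $V_u=\tilde h_u^{-1}h_u$ satisfies
$$\tfrac d{du}V_u=\Big(\Ad(\tilde h_u^{-1})(\fa-\DD H_n)(\cdot+u\alpha)\Big)V_u ,$$
and the coefficient has $C^r$ norm at most $C_re^{-R_n/4}$. Gronwall's inequality in the algebra $C^r$ gives $\|V_u-I\|_{C^r}\le C_re^{-R_n/5}$. Hence $h_u\tilde h_u^{-1}=I+\tilde h_u(V_u-I)\tilde h_u^{-1}$ has $C^r$ norm at most $C_r$. With $L_u=h_u\tilde h_u^{-1}K_n(\cdot+u\alpha)$ we obtain
\begin{equation}\label{eq-rep}
h_u=L_u\,a(\tau_u)K_n^{-1},\qquad\|L_u\|_{C^r}+\|\tau_u\|_{C^r}\le\exp(C_rR_{n-2})\qquad(|u|\le R_n^2).
\end{equation}

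\medskip
\noindent{\bf Step 4}: The three properties.

The function $u\mapsto\sup_z\log\|h_u(z)\|$ is even, subadditive and locally bounded. At $u=R_n^2$ it is at most $C\sqrt{R_n}$. This proves (a). For (b), use \eqref{eq-rep} with $n$ of the right parity and $R_{n-2}^2\le s\le R_n^2$.

For (c), choose $n$ with $\sqrt{R_{n+1}}\le s<\sqrt{R_{n+2}}$, so that $R_n^3\le s^{1/n}$. For $|u|\le s$ the angle $2\pi k_n'\cdot(z+u\alpha)$ stays within $2\pi/100$ of its value at $u=0$. So for one choice of $\trig$, the function $\partial D_n(z+u\alpha)$ has constant sign and modulus at least $1/(6R_n^3)$ on $[-s,s]$. Take the cocycle with this choice and with the parity of $n$, and use \eqref{eq-rep} with $n+2$ in place of $n$. As $\psi_{n+2}=\psi_n+D_n+E_{n+2}$, we have
$$\tau_u(z)=D_n(z+u\alpha)-D_n(z)+O(R_n),\qquad\log\|L_u(z)\|=O(R_n).$$
For $Z^\pm=\Ad(K_{n+2}(z))e_\pm$ it follows that $\log\|Z_u^\pm\|=\pm\tau_u(z)+O(R_n)$. Exchange $Z^+$ and $Z^-$ if $\partial D_n$ is negative. The left side of the inequality in (c) is then at least $(u'-u)/(6R_n^3)-CR_n$. This suffices, because $n\to\infty$ as $s\to\infty$.
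\end{proof}

\subsection{Construction of the smooth system $(M,\mu,T)$}

\subsubsection{} Let $J\in\N$ and $\beta=J\omega$. For $x\in\T$ and $j\in\Z$ let $g_j(x)\in G$ be the block diagonal matrix whose component in $G_{i,k}$ is $h^i_{Jj}(x,0)$, for all $i$ and $k$. On $X=\T\times Y$ define
$$f(x,y)=(x+\beta,g_1(x)y),\qquad\text{so that}\qquad f^j(x,y)=(x+j\beta,g_j(x)y).$$
This diffeomorphism preserves $dx\,d\nu$. We write $\bx=(x,y)$ and $y_j=g_j(x)y$.

\begin{lem}\label{lem-riesz}
If $J$ is large enough, then for every $x$ and every finite family of second differences $\theta_j$, of sizes $m_j$,
$$\int\Big(\sum_j\theta_j(y_j)\Big)^2d\nu(y)\ge c\sum_jm_j^2 .$$
\end{lem}

\begin{proof}
Proposition \ref{prop-cocycle}(c) with $\ep=1/4$ gives $\max_i\|h^i_u(z)\|\ge e^{\sqrt u}$ for all $z$ and all large $u$. Let $j<j'$. We can write $g_{j'}(x)g_j(x)^{-1}=h'h$, where $h$ lies in some block $G_{i',3}$, $\|h\|\ge e^{\sqrt{J(j'-j)}}$, and $h'$ commutes with that block. Composition with $h'$ preserves $S_{i',3}$. By Theorem \ref{thm-decay} and Lemma \ref{lem-second},
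$$\Big|\int\theta_j(y_j)\theta_{j'}(y_{j'})\,d\nu\Big|\le Ce^{-\sqrt{J(j'-j)}/2}m_jm_{j'},\qquad\int\theta_j(y_j)^2d\nu\ge cm_j^2 ,$$
with constants independent of $J$. Since $2m_jm_{j'}\le m_j^2+m_{j'}^2$, the diagonal terms dominate when $J$ is large.
\end{proof}

{\bf We keep such a $J$ for the rest of the paper.}

\subsubsection{} Let $\rho(x,y)=1+\varphi(y)\in[\frac34,\frac54]$. Define $\gamma(\bx,v)=(f\bx,v-\rho(\bx))$ on $X\times\R$, and define $\rho_j$ by $\gamma^j(\bx,v)=(f^j\bx,v-\rho_j(\bx))$. The quotient $M=(X\times\R)/\langle\gamma\rangle$ is a compact connected manifold, and $dx\,d\nu\,dv$ induces a smooth probability measure $\mu$ on it. We put
$$T_t(\bx,v)=(\bx,v+t),\qquad T=T_1 .$$
Functions on $M$ are identified with $\gamma$-invariant functions on $X\times\R$. Fix a smooth function $\kappa\ge0$ on $X\times\R$, supported in $|v|\le2$, with $\sum_j\kappa\circ\gamma^j=1$. For $B$ on $M$,
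\begin{equation}\label{eq-unfold}
\int_MB\,d\mu=\int_{X\times\R}\kappa B,\qquad B(\bx,t)=\sum_{j\in\Z}(\kappa B)(f^j\bx,t-\rho_j(\bx)).
\end{equation}

\begin{prop}\label{prop-zero}
We have $\sup_M\|DT_t\|=e^{o(t)}$ as $t\to\infty$, and $h_{\rm top}(T)=0$.
\end{prop}

\begin{proof}
By Proposition \ref{prop-cocycle}(a), $\sup_x\|\Ad(g_j(x))\|=e^{o(j)}$. This bounds the derivative of $f^j$ along $Y$. The derivative in $x$ is controlled by
$$g_j'(x)g_j(x)^{-1}=\sum_{k=0}^{j-1}\Ad\big(g_{j-k-1}(x+(k+1)\beta)\big)\,(g_1'g_1^{-1})(x+k\beta).$$
Hence $Df^j$ and $D\rho_j$ have size $e^{o(j)}$. In local coordinates $T_t(\bx,v)=(f^j\bx,v+t-\rho_j(\bx))$ with $j=O(t)$, and the first claim follows. The second follows by applying to powers of $T$ the bound $h_{\rm top}(T)\le\dim M\cdot\log^+{\rm Lip}(T)$ of \cite[Theorem 3.2.9]{KH}.
\end{proof}

\subsection{Independence of the scenery at distant times}

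\subsubsection{} We restate Proposition \ref{prop-cocycle}(c) in discrete time. Let $0<\ep\le1/2$ and let $\ell$ be a large integer. Use (c) with $s=J\ell^{1/\ep}$ and with $\ep^2/4$ in place of $\ep$. Place $Z^+$ in the Lie algebra of $G_{i,1}$ and $Z^-$ in that of $G_{i,2}$. For every $x$ we obtain \emph{commuting} nilpotent elements $Z^\pm$ such that $\lambda_j^\pm=\|\Ad(g_j(x))Z^\pm\|$ satisfy
\begin{equation}\label{eq-hyp}
\min\Big(\frac{\lambda^+_{j'}}{\lambda^+_j},\frac{\lambda^-_j}{\lambda^-_{j'}}\Big)\ge\exp\big((j'-j)^{1-\ep}\big)\qquad\text{if }\ |j|,|j'|\le\ell^{1/\ep},\ \ j'-j\ge\ell .
\end{equation}
If $y'=e^{vZ^\pm}y$, then $d(y_j,y_j')\le C|v|\lambda_j^\pm$.

For $x\in\T$, an interval $I$ and $\Lambda\ge1$, let $\LL_x(I,\Lambda)$ be the set of complex functions $W$ on $Y$ with
$$|W|\le1,\qquad|W(y)-W(y')|\le\Lambda\max_{j\in I\cap\Z}d(y_j,y_j').$$
The next lemma takes the place of the exact independence of distinct sites in \cite{HSY}.

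\begin{lem}\label{lem-indep}
Let $0<\ep\le1/2$, and let $\ell\in\N$ be large in terms of $\ep$. If $b\in\Z$,
$$W\in\LL_x([b-\ell^{1/\ep},b-2\ell],\Lambda)\quad\text{and}\quad V\in\LL_x([b,b+\ell^{1-\ep}],\Lambda),$$
then $\big|\int WV\,d\nu-\int W\,d\nu\int V\,d\nu\big|\le\Lambda\exp(-\ell^{1-\ep})$.
\end{lem}

\begin{proof}
Replacing $(x,y)$ by $f^{b-\ell}(x,y)$, we may assume $b=\ell$. Use \eqref{eq-hyp} with $\ep/2$ in place of $\ep$, and scale $Z^+$ so that $\lambda_0^+=1$. Let $P\psi=\int_0^1\psi\circ e^{vZ^+}dv$. For $0\le v\le1$ we have $|W\circ e^{vZ^+}-W|\le C\Lambda\exp(-\ell^{1-\ep/2})$. Therefore
$$\int WV\,d\nu=\int P(WV)\,d\nu=\int W\cdot PV\,d\nu+O\big(\Lambda\exp(-\ell^{1-\ep/2})\big).$$
As a function of $y_\ell$, $V$ has Lipschitz norm at most $\Lambda\exp(C\ell^{1-\ep})$. In that variable $P$ averages along $\Ad(g_\ell(x))Z^+$, whose norm is at least $\exp(\ell^{1-\ep/2})$. By \eqref{eq-avg},
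$$\Big\|PV-\int V\,d\nu\Big\|_2\le C\Lambda\exp\big(C\ell^{1-\ep}-\tfrac14\ell^{1-\ep/2}\big).$$
For large $\ell$ these two estimates give the claim.
\end{proof}

\subsubsection{} For a function $A$ on $X$ let $\E A(x)=\int A(x,y)\,d\nu(y)$. Then $\E(A\circ f^j)(x)=\E A(x+j\beta)$. Although the derivatives of $f^j$ are large, the fiber averages of products stay uniformly smooth.

\begin{lem}\label{lem-smooth}
For $k,r\in\N$ there is $C$ such that for all $j_1,\dots,j_k\in\Z$ and all smooth $A_1,\dots,A_k$ on $X$,
$$\Big\|\E\prod_{i=1}^kA_i\circ f^{j_i}\Big\|_{C^r(\T)}\le C\prod_{i=1}^k\|A_i\|_{C^{2r}} .$$
\end{lem}

\begin{proof}
We use induction on $k$, the case $k=1$ being clear. We may assume that $\|A_i\|_{C^{2r}}\le1$, that $0=j_1\le\dots\le j_k=D$, and that $D$ is large in terms of $k$ and $r$.

We begin with a crude bound. Proposition \ref{prop-cocycle}(b) gives $g_j(x)=L_j(x)e^{\tau_j(x)}K(x)^{-1}$ for $0\le j\le D$. Here $\tau_j$ is a diagonal matrix, and $L_j^{\pm1},\tau_j$ have $C^{2r}$ norms at most $e^{C\sqrt D}$. By invariance of $\nu$, the factor $K(x)^{-1}$ can be omitted from the fiber integral. For $x$ near a point $x_0$, write
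$$L_j(x)e^{\tau_j(x)}y=\Big(L_j(x)e^{\tau_j(x)-\tau_j(x_0)}L_j(x_0)^{-1}\Big)L_j(x_0)e^{\tau_j(x_0)}y .$$
The bracket equals $I$ at $x_0$, and its derivatives there of order at most $2r$ are bounded by $e^{C\sqrt D}$. So the fiber average of our product, or of any subproduct, has $C^{2r}$ norm at most $e^{C\sqrt D}$.

Next let $\eta=1/(10k)$ and $d_i=D-j_i$. Let $i$ be the first index with $d_{i+1}\le D^{-\eta}d_i$. It exists since $d_k=0$, and $d_i\ge D^{9/10}$. Let $\Pi'$ be the product of the first $i$ factors and $\Pi''$ the product of the others. Put $\ell=\lfloor d_i/4\rfloor$. Then $j_{i+1}-j_i\ge2\ell$ and $d_{i+1}\le d_i^{1-\eta}\le\ell^{1-\eta/2}$. Lemma \ref{lem-indep}, with $\ep=\eta/2$ and $b=j_{i+1}$, shows that
$$F=\E(\Pi'\Pi'')-\E\Pi'\cdot\E\Pi''$$
satisfies $\|F\|_{C^0}\le\exp(-D^{3/4})$. By interpolation and the crude bound,
$$\|F\|_{C^r}\le C\|F\|_{C^0}^{1/2}\|F\|_{C^{2r}}^{1/2}\le C.$$
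The inductive hypothesis bounds $\E\Pi'$ and $\E\Pi''$ in $C^r$, and the lemma follows.
\end{proof}

\subsection{Frequencies away from zero}

From here on $Q\ge2$ is fixed and $t$ is a large real number. A quantity is \emph{negligible} if it is $O(t^{-p})$ for every $p$, uniformly in $x$ and in the other data allowed by the statement at hand. We write $\approx$ for equality up to a negligible error, measured in the supremum norm for functions. Put $\Phi_{a,b}(y)=\sum_{a\le j<b}\varphi(y_j)$, so that $\rho_b=b+\Phi_{0,b}$.

\begin{prop}\label{prop-osc}
Let $b\in[t/4,4t]$ be an integer, let $W\in\LL_x([-t^Q,0],t^Q)$ and $V\in\LL_x([b,5t],t^Q)$, and let $t^{-1/10}\le|\xi|\le t^{1/10}$. Then $\int WVe^{i\xi\Phi_{0,b}}d\nu$ is negligible.
\end{prop}

\begin{proof}
Let $\ell=\lceil t^{1/100}\rceil$, and use \eqref{eq-hyp} with $\ep=1/(100Q)$. The unitary groups $U^\pm(v)\psi=\psi\circ e^{vZ^\pm}$ commute. Let $0\le n\le b$ and $-t^Q\le j\le5t$. If $|v|\le2/\lambda_n^+$, then applying $e^{vZ^+}$ to $y$ moves $y_j$ by at most $Ce^{-\sqrt\ell}$ for $j\le n-\ell$. If $|v|\le2/\lambda_n^-$, the same holds for $e^{vZ^-}$ and $j\ge n+\ell$.

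\medskip
\noindent{\bf Step 1}: Successive averages.

Let $q=\lfloor b/\ell^3\rfloor\ge t^{9/10}$. For $1\le k\le q$ put
$$P_k=\int_0^1U^+\big(v/\lambda^+_{k\ell^3}\big)\,dv,\qquad F_k=P_k\cdots P_q\big(Ve^{i\xi\Phi_{0,b}}\big).$$
The operator $P_k\cdots P_q$ is an average of operators $U^+(v)$ with $0\le v\le2/\lambda^+_{k\ell^3}$. Hence our integral is $\approx\int WF_1\,d\nu$. Since $\|F_q\|_2\le1$, it is enough to prove that for $k<q$
\begin{equation}\label{eq-contract}
\|F_k\|_2^2\le(1-ct^{-9/20})\|F_{k+1}\|_2^2+\text{negligible}.
\end{equation}

Fix $k$, and put $n=k\ell^3$, $n'=(k+1)\ell^3$,
$$\Psi=\Phi_{0,n'-\ell},\qquad V'=P_{k+1}\cdots P_q\big(Ve^{i\xi\Phi_{n'-\ell,b}}\big).$$
Then $|V'|\le1$. Using that $U^-$ commutes with each $P_k$, we get
\begin{equation}\label{eq-V}
F_{k+1}\approx e^{i\xi\Psi}V',\qquad U^-(v)V'\approx V'\quad\text{for }|v|\le1/\lambda^-_{n'-2\ell}.
\end{equation}

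\medskip
\noindent{\bf Step 2}: The temporal distance.

Define $\Delta\ge0$ by $\Delta^2=\|F_{k+1}\|_2^2-\|P_kF_{k+1}\|_2^2$. For a number $v_0\in(0,1]$ to be chosen, put $U_\pm=U^\pm(v_0/\lambda_n^\pm)$. For all real $u$,
$$|1-e^{iv_0u}|^2\le\min(4,u^2)\le C\Big(1-\Big|\int_0^1e^{ivu}dv\Big|^2\Big).$$
So the spectral theorem gives $\|F_{k+1}-U_+F_{k+1}\|_2\le C\Delta$. By \eqref{eq-V},
$$\big\|e^{i\xi(1-U_+)\Psi}V'-U_+V'\big\|_2\le C\Delta+\text{negligible}.$$
Apply $U_-$ to the function inside the norm. By \eqref{eq-V} it changes $V'$ and $U_+V'$ negligibly. Subtracting the two functions, we obtain
\begin{equation}\label{eq-temporal}
\big\|(e^{i\xi\Theta}-1)V'\big\|_2\le C\Delta+\text{negligible},\qquad\Theta=(1-U_-)(1-U_+)\Psi .
\end{equation}

Now $\Theta=\sum_{0\le j<n'-\ell}\theta_j(y_j)$, where $\theta_j$ is a second difference of size
$$m_j=\min(1,v_0\lambda_j^+/\lambda_n^+)\min(1,v_0\lambda_j^-/\lambda_n^-).$$
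If $|j-n|\ge\ell$, then $m_j\le e^{-\sqrt\ell}$. Thus $\Theta\approx\Theta_0:=\sum_{|j-n|<\ell}\theta_j(y_j)$. The number $\max_{|j-n|<\ell}m_j$ is continuous in $v_0$, equals $1$ at $v_0=1$, and tends to $0$ with $v_0$. Choose $v_0$ so that it equals $t^{-1/8}$. Lemmas \ref{lem-second} and \ref{lem-riesz} give
$$|\xi\Theta_0|\le Ct^{1/10+1/100-1/8}\le1,\qquad\xi^2\int\Theta_0^2\,d\nu\ge ct^{-1/5-1/4}=ct^{-9/20}.$$
By the first inequality and \eqref{eq-temporal},
\begin{equation}\label{eq-weighted}
\xi^2\int\Theta_0^2|V'|^2d\nu\le C\Delta^2+\text{negligible}.
\end{equation}

\medskip
\noindent{\bf Step 3}: Removing the weight.

For $|j-n|<\ell$ the ratios $\lambda_j^\pm/\lambda_n^\pm$ are at most $e^{C\ell}$. So $\Theta_0^2$, as a function of $y_n$, has Lipschitz norm at most $e^{C\ell}$. Let $P^-=\int_0^1U^-(v/\lambda^-_{n'-2\ell})\,dv$. In the variable $y_n$ this operator averages along a nilpotent element of norm $\lambda_n^-/\lambda^-_{n'-2\ell}\ge\exp(\frac12\ell^{3/2})$. By \eqref{eq-avg}, $P^-(\Theta_0^2)-\int\Theta_0^2\,d\nu$ has negligible $L^2$ norm. With \eqref{eq-V} we get
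$$\int\Theta_0^2|V'|^2d\nu\approx\int P^-(\Theta_0^2)|V'|^2d\nu\approx\|F_{k+1}\|_2^2\int\Theta_0^2\,d\nu .$$
Inserting this in \eqref{eq-weighted} proves \eqref{eq-contract}.
\end{proof}

\subsection{Frequencies near zero}

For small $\xi$ we solve a twisted cohomological equation to any given order, up to terms that Lemma \ref{lem-indep} will remove.

\begin{lem}\label{lem-formal}
For every $n\in\N$ there are $r,C_*\in\N$ with the following property. Let $w\ge2$ be an integer, and let $A_0,\dots,A_{n-1}$ be smooth functions on $X$ with $\|A_k\|_{C^r}\le1$ and $\int_XA_0=0$. Then for $0\le k<n$ there are functions $H_k,G_k$ on $X$ and integers $\ell_k\in[w,w^{C_*}]$ such that
$$|H_k|\le w^{C_*},\qquad\E G_k=0,\qquad w^{-C_*}G_k(x,\cdot)\in\LL_x([0,\sqrt{\ell_k}],1)\ \text{ for all }x,$$
and, for $|\xi|\le1$,
\begin{equation}\label{eq-formal}
\Big|\sum_{k<n}\xi^k\Big(A_k-\big(H_k-e^{-i\xi\rho}H_k\circ f\big)-G_k\circ f^{2\ell_k}\Big)\Big|\le w^{C_*}|\xi|^n .
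\end{equation}
\end{lem}

\begin{proof}
In this proof $C$ is an integer depending only on $n$. It is enlarged a bounded number of times. Call a function \emph{$r'$-tame} if it is a sum of at most $w^C$ products, each having at most $C$ factors $A\circ f^j$ with $A$ smooth, $\|A\|_{C^{r'}}\le w^C$ and $0\le j\le w^C$.

Let $\Omega$ be $(2r'+6)$-tame, with $r'\ge1$ and $\int_X\Omega=0$. Lemma \ref{lem-smooth} gives $\|\E\Omega\|_{C^{r'+3}}\le w^C$. Since $\beta$ is a quadratic irrational, $|1-e^{2\pi ij\beta}|\ge c/|j|$ for $j\ne0$. Fourier series therefore give a smooth $h$ on $\T$ with
$$h(x)-h(x+\beta)=\E\Omega(x),\qquad\|h\|_{C^{r'}}\le w^C .$$
Put $\Omega^\circ=\Omega-\E\Omega$. Choose an integer $\ell\in[w,w^C]$ such that all the times $j$ occurring in $\Omega$ are at most $\sqrt\ell$. Then $w^{-C}\Omega^\circ(x,\cdot)\in\LL_x([0,\sqrt\ell],1)$. The function $H=h+\sum_{0\le j<2\ell}\Omega^\circ\circ f^j$ is $r'$-tame, and
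$$\Omega=H-H\circ f+\Omega^\circ\circ f^{2\ell}.$$

Apply this for $k=0,1,\dots,n-1$ in turn to
$$\Omega_k=A_k+\sum_{j=1}^k\frac{(-i\rho)^j}{j!}H_{k-j}\circ f ,$$
and call the resulting objects $H_k$, $G_k=\Omega_k^\circ$ and $\ell_k$. The function $\Omega_0$ has zero mean by assumption. For $k\ge1$ we first add a constant to $H_{k-1}$ so that $\int_X\Omega_k=0$. This is possible because $\int_X\rho=1$. The constant has modulus at most $w^C$, and it does not affect the earlier equations. If $r$ is large in terms of $n$, all the functions obtained are $1$-tame.

By construction, the Taylor coefficients of order less than $n$ of the sum in \eqref{eq-formal} vanish at $\xi=0$. Taylor's formula for $e^{-i\xi\rho}$ gives the bound.
\end{proof}

\subsection{Equidistribution of the fibers}

\subsubsection{} Fix smooth functions $\chi,\zeta:\R\to[0,1]$. The function $\chi$ equals $1$ on $[\frac12,2]$ and is supported in $[\frac14,4]$. The function $\zeta$ equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. For smooth $B$ on $M$ let
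$$\widehat B_\xi(\bx)=\frac1{2\pi}\int(\kappa B)(\bx,v)e^{-i\xi v}dv .$$
Given $x$ and $W\in\LL_x([-t^Q,0],t^Q)$, put
\begin{equation}\label{eq-low}
I(B)=\sum_j\chi(j/t)\iint\zeta(t^{1/10}\xi)\,W(y)\,\widehat B_\xi(f^j\bx)\,e^{i\xi(t-\rho_j(\bx))}\,d\xi\,d\nu(y).
\end{equation}

\begin{lem}\label{lem-reduce}
Let $r\ge2$. Suppose that $|\partial_v^r(\kappa B)|\le1$, and that $(\kappa B)(x',\cdot,v)\in\LL_{x'}([0,t],t)$ for all $x'$ and $v$. Then
$$\int W(y)B(x,y,t)\,d\nu(y)=I(B)+O\big(t^{1-(r-1)/10}\big).$$
\end{lem}

\begin{proof}
Only indices $j\in[t/2,2t]$ contribute to the sum in \eqref{eq-unfold}. By Fourier inversion, the left side therefore equals \eqref{eq-low} with $\zeta$ replaced by $1$. Since $|\widehat B_\xi|\le|\xi|^{-r}$, the range $|\xi|\ge t^{1/10}$ contributes $O(t^{1-(r-1)/10})$ to the difference. In the range $t^{-1/10}\le|\xi|\le t^{1/10}$ the integral over $Y$ is negligible, by Proposition \ref{prop-osc} with $b=j$ and $V(y)=\widehat B_\xi(f^j\bx)$.
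\end{proof}

\begin{prop}\label{prop-fiber}
For every $p\in\N$ there is $r$ with the following property. For every $Q\ge2$ there is $C$ such that for all $t\ge1$, $x\in\T$, $W\in\LL_x([-t^Q,0],t^Q)$ and all smooth $B$ with $\int B\,d\mu=0$,
$$\Big|\int W(y)B(x,y,t)\,d\nu(y)\Big|\le Ct^{-p}\|B\|_{C^r}.$$
\end{prop}

\begin{proof}
Let $n=10p+30$, and let $r\ge n$ and $C_*$ be as in Lemma \ref{lem-formal}. We may assume that $t$ is large and that $\|B\|_{C^r}$ is a small constant depending on $p$. By Lemma \ref{lem-reduce} it suffices to show that $I(B)=O(t^{-p})$.

As $\kappa$ has compact support,
$$\widehat B_\xi=\sum_{k<n}\xi^kA_k+O(|\xi|^n),\qquad A_k=\frac1{2\pi k!}\int(-iv)^k(\kappa B)(\cdot,v)\,dv .$$
Here $\|A_k\|_{C^r}\le1$, and $\int_XA_0=0$ by \eqref{eq-unfold}. Apply Lemma \ref{lem-formal} with $w=\lfloor t^{1/C_*}\rfloor$, and substitute \eqref{eq-formal} in \eqref{eq-low}. The error $O(t|\xi|^n)$ contributes $O(t^{2-n/10})$.

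The terms with $G_k$ involve the integrals
$$\int W(y)e^{-i\xi\rho_j(\bx)}\,G_k(f^{j+2\ell_k}\bx)\,d\nu(y).$$
We have $We^{-i\xi\rho_j}\in\LL_x([-t^Q,j],2t^Q)$, $\E G_k=0$ and $w\le\ell_k\le t$. Choose $\ep$, depending only on $Q$ and $C_*$, so that $w^{1/\ep}\ge t^Q+6t$. Lemma \ref{lem-indep} with $\ell=\ell_k$ and $b=j+2\ell_k$ shows that these integrals are negligible.

Since $\rho_{j+1}=\rho_j+\rho\circ f^j$, summation by parts turns the terms with $H_k$ into
$$\sum_j\Big(\chi\big(\tfrac jt\big)-\chi\big(\tfrac{j-1}t\big)\Big)\int W(y)H_k(f^j\bx)\Big(\int\xi^k\zeta(t^{1/10}\xi)e^{i\xi(t-\rho_j(\bx))}d\xi\Big)d\nu(y).$$
The first factor vanishes unless $j\le t/2+1$ or $j\ge2t$. For such $j$ we have $|t-\rho_j|\ge t/4$. Hence the inner integral is negligible, by repeated integration by parts in $\xi$.
\end{proof}

\subsubsection{} For the central limit theorem we need a bound for products as well. Let $B$ be smooth, $|v|\le2$ and $u\in\R$, and let $I_u$ be the closed interval with endpoints $0$ and $2u$. Then
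\begin{equation}\label{eq-lip}
|B(x,y,v+u)-B(x,y',v+u)|\le C(1+|u|)\|B\|_{C^1}\max_{j\in I_u\cap\Z}d(y_j,y_j').
\end{equation}
Indeed, for each $y$ only boundedly many terms in \eqref{eq-unfold} are nonzero. Their indices $j$ lie within a bounded distance of $I_u$, and $\rho_j$ is a sum of $|j|$ values of $\pm\rho$.

\begin{lem}\label{lem-pair}
Let $B$ be smooth with zero mean, and put $B_\tau=B\cdot B\circ T_\tau$. There is $C=C(B,Q)$ such that for $t\ge1$, $0\le\tau\le t^{1/100}$ and $W\in\LL_x([-t^Q,0],t^Q)$,
$$\Big|\int W(y)B_\tau(x,y,t)\,d\nu(y)\Big|\le C(1+\tau)^{-2}.$$
\end{lem}

\begin{proof}
We may assume that $t$ is large. The $v$-derivatives of $B_\tau$ are bounded uniformly in $\tau$. By \eqref{eq-lip}, Lemma \ref{lem-reduce} applies with $r=21$ to a fixed multiple of $B_\tau$. It remains to estimate
$$I(B_\tau)=\sum_j\chi(j/t)\iint W(y)\,(\kappa B_\tau)(f^j\bx,v)\,\mathcal K(t-\rho_j(\bx)-v)\,dv\,d\nu(y),$$
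where $\mathcal K(v)=\frac1{2\pi}\int\zeta(\xi/\delta)e^{i\xi v}d\xi$ and $\delta=t^{-1/10}$. This kernel satisfies
$$|\mathcal K(v)|+\delta^{-1}|\mathcal K'(v)|\le C\delta(1+\delta|v|)^{-2}.$$
Let $\ell=\lceil t^{1/20}\rceil$. The numbers $\rho_j(\bx)$ are $\frac34$-separated. So replacing $\mathcal K(t-\rho_j-v)$ by $\mathcal K(t-\rho_{j-2\ell})$ causes a total error $O(\delta\ell)=O(t^{-1/20})$, which is acceptable.

Put $A=\int(\kappa B_\tau)(\cdot,v)\,dv$. Up to a constant factor, $W\mathcal K(t-\rho_{j-2\ell})$ lies in $\LL_x([-t^Q,j-2\ell],t^Q)$ and $A\circ f^j$ lies in $\LL_x([j,j+2\tau],t)$. By Lemma \ref{lem-indep} we may replace $A(f^j\bx)$ by $\E A(x+j\beta)$ with a negligible error. For every $x'$,
$$\E A(x')=\iint(\kappa B)(x',y,v)\,B(x',y,v+\tau)\,d\nu(y)\,dv=O\big((1+\tau)^{-2}\big)$$
by Proposition \ref{prop-fiber}. Since $\sum_j|\mathcal K(t-\rho_{j-2\ell})|\le C$, the lemma follows.
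\end{proof}

\subsection{Proof of the Main Theorem}

\subsubsection{Entropy and mixing} Part (1) is Proposition \ref{prop-zero}. For part (2) we may assume $\int B\,d\mu=0$. By \eqref{eq-unfold},
$$\int A\cdot B\circ T_t\,d\mu=\int_\T\int_{-2}^2\int_Y(\kappa A)(x,y,v)\,B(x,y,v+t)\,d\nu(y)\,dv\,dx .$$
After division by $C\|A\|_{C^1}$, the function $(\kappa A)(x,\cdot,v)$ lies in $\LL_x(\{0\},1)$. For $t\ge3$, Proposition \ref{prop-fiber} bounds the inner integral by $Ct^{-p}\|A\|_{C^1}\|B\|_{C^r}$. For $1\le t\le3$ the bound is trivial. This proves (2). In particular $T$ is mixing.

\subsubsection{The central limit theorem} We use the classical recursion for characteristic functions. Fix a smooth real $B$ of zero mean and $\lambda\in\R$. For large $N$ put
$$X_n=B\circ T^n,\qquad e_n=\exp\Big(\frac{i\lambda}{\sqrt N}\sum_{k=0}^{n-1}X_k\Big),\qquad t=\lfloor N^{1/4}\rfloor,\qquad m=\lfloor t^{1/200}\rfloor .$$
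Let $2t\le n\le N$. Taylor's formula gives
\begin{align*}
e_{n+1}-e_n&=\frac{i\lambda}{\sqrt N}X_ne_n-\frac{\lambda^2}{2N}X_n^2e_n+O(N^{-3/2}),\\
e_n&=e_{n-m}\Big(1+\frac{i\lambda}{\sqrt N}\sum_{\tau=1}^mX_{n-\tau}\Big)+O(m^2/N).
\end{align*}
Also $|e_k-e_{k'}|\le C|k-k'|/\sqrt N$. With $b_\tau=\int X_{n-\tau}X_ne_{n-\tau-t}\,d\mu$ we obtain
\begin{equation}\label{eq-rec}
\int(e_{n+1}-e_n)\,d\mu=\frac{i\lambda}{\sqrt N}\int X_ne_{n-m}\,d\mu-\frac{\lambda^2}{2N}\Big(b_0+2\sum_{\tau=1}^mb_\tau\Big)+O\Big(\frac{mt}{N^{3/2}}\Big).
\end{equation}

For $0\le k\le N$ the function $e_k\circ T^{-k}$ involves only $X_{-k},\dots,X_{-1}$. By \eqref{eq-lip}, its product with $\kappa$, restricted to a fiber $\{x\}\times Y\times\{v\}$, lies in $\LL_x([-2N,0],CN^2)$. Since $m$ and $t$ are comparable to fixed positive powers of $N$, these functions are admissible weights $W$ at the times $m+v$ and $t+v$, for a suitable fixed $Q$. Using invariance of $\mu$ and \eqref{eq-unfold}, we draw three conclusions, each uniform in $n$.
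\begin{itemize}
\item Proposition \ref{prop-fiber} with $p$ large gives $\int X_ne_{n-m}\,d\mu=O(1/N)$.
\item For fixed $\tau$, Proposition \ref{prop-fiber} applied to $B_\tau-\int B_\tau\,d\mu$ gives
$b_\tau=\Cor_\tau(B,B)\int e_n\,d\mu+o(1)$ as $N\to\infty$.
\item Lemma \ref{lem-pair} gives $|b_\tau|\le C(1+\tau)^{-2}$ for $0\le\tau\le m$.
\end{itemize}
Hence \eqref{eq-rec} becomes
$$\int e_{n+1}\,d\mu=\Big(1-\frac{\lambda^2\sigma^2(B)}{2N}\Big)\int e_n\,d\mu+o(1/N),$$
uniformly for $2t\le n\le N$. As $\int e_{2t}\,d\mu\to1$, we get $\int e_N\,d\mu\to\exp(-\lambda^2\sigma^2(B)/2)$. L\'evy's continuity theorem gives the convergence in (3).

\subsubsection{The variance} The smooth function $\Sigma=\sum_jj\,\kappa\circ\gamma^j$ on $X\times\R$ satisfies $\Sigma\circ\gamma=\Sigma-1$. So $\Sigma\circ T_1-\Sigma$ is a smooth function on $M$. Let $c_0$ be its mean, and let $B=\Sigma\circ T_1-\Sigma-c_0$. Since $\Sigma(\bx,v)\ge\frac45v-2$ for large $v$, we have $c_0>0$.

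Suppose that $\sigma^2(B)=0$. As $\sum_n|n||\Cor_n(B,B)|<\infty$, the ergodic sums of $B$ are bounded in $L^2$. Thus $B=h\circ T-h$ for some real $h\in L^2(\mu)$. The functions
$$e^{2\pi i(\Sigma-h)}\quad\text{and}\quad e^{2\pi i(x+\beta\Sigma-\beta h)}$$
are well defined on $M$. They are eigenfunctions of $T$, with eigenvalues $e^{2\pi ic_0}$ and $e^{2\pi i\beta c_0}$. Since $T$ is mixing, both $c_0$ and $\beta c_0$ are integers. This contradicts the irrationality of $\beta$. Hence $\sigma^2(B)>0$, and the Main Theorem is proved. \qed

\end{document}
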